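\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathrm{cc}}
\newcommand{\LIS}{\mathrm{LIS}}

\begin{document}

\title{Optimal depth-robust graphs and the cumulative cost\\ of data-independent memory-hard functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lemma of Valiant from 1977 says that in an $n$-vertex directed acyclic graph of constant indegree, one can delete $O(nk/\log n)$ vertices so that no path with more than $n/2^k$ vertices remains. This was known to be tight for $k=O(1)$ and for $k=\Omega(\log n)$, and the range in between was open. We show that a single graph of indegree $2$ matches the bound for all $k$ at once. The random graph DRSample, which was designed for password hashing, has this property with high probability.

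As a consequence, the largest cumulative pebbling cost of an $n$-vertex graph of constant indegree is $\Theta(n^2\log\log n/\log n)$. This cost is the standard measure of strength for data-independent memory-hard functions, and the best previous lower bound was $\Omega(n^2/\log n)$. We also determine the largest cost, up to a constant factor, for every other indegree. Finally, we find the exact exponent for depth reduction by edge deletion. For $0<\alpha<1/2$, deleting an $\alpha$ fraction of the edges can always reduce depth $D$ to $D^{1-2\alpha+o(1)}$, and the exponent $1-2\alpha$ is optimal.

The lower bounds rest on an inequality for longest increasing subsequences. We derive it from the forgetting strategy that Saks and Seshadhri used to estimate the distance to monotonicity of a data stream.
\end{abstract}

\section{Introduction}

The \emph{depth} of a directed acyclic graph (DAG) is the largest number of vertices on a directed path. A DAG is \emph{$(e,d)$-depth-robust} if its depth is at least $d$ after the deletion of any set of at most $e$ vertices. Sparse graphs cannot be very depth-robust. Valiant \cite{Val77} proved that a DAG with $M$ edges and depth at most $2^L$ has, for each integer $0\le k\le L$, a set of at most $kM/L$ edges whose deletion leaves depth at most $2^{L-k}$. So in an $n$-vertex DAG of constant indegree, $O(nk/\log n)$ vertex deletions bring the depth down to $n/2^k$.

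Valiant's motivation was circuit complexity. Much of the current interest comes from password hashing. A \emph{data-independent memory-hard function} is specified by a DAG of small indegree, in which the value of each vertex is the hash of the values of its parents. The designer wants every evaluation, including a parallel one, to occupy a lot of memory for a long time.

This goal is formalized by a game. A \emph{pebbling} of a DAG $G$ is a sequence of vertex sets $P_0=\emptyset,P_1,P_2,\ldots$ such that every vertex of $P_t\setminus P_{t-1}$ has all its parents in $P_{t-1}$, and every sink belongs to some $P_t$. Its cost is $\sum_t|P_t|$. The \emph{cumulative pebbling cost} $\cc(G)$ is the least cost of a pebbling. Alwen and Serbinenko \cite{AS15} introduced this measure and showed that it governs the amortized memory cost of the associated function in the parallel random oracle model. For constant indegree, every graph has cost $O(n^2\log\log n/\log n)$ \cite{AB16}, and some graphs have cost $\Omega(n^2/\log n)$ \cite{ABP17}.

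The gap between these bounds comes from a gap in our knowledge of depth-robustness. Graphs matching Valiant's lemma were known only at the two ends of the range of $k$, while the pebbling upper bound uses $k=\Theta(\log\log n)$. Blocki et al.\ \cite{BHK19} conjectured that sufficiently robust graphs exist for this value of $k$. Blocki and Cinkoske \cite{BC21} posed the whole intermediate range as an open problem. We settle both questions.

\subsection{Results}

Throughout, $\log$ is the logarithm to base $2$. The first theorem shows that Valiant's lemma is tight for every $k$.

\begin{theorem}\label{thm:robust}
There is a constant $c>0$ such that, for all large $n$, some $n$-vertex DAG of indegree $2$ is
\[
\left(\frac{cnk}{\log n},\ \frac{n}{40\cdot 2^k}\right)\text{-depth-robust}
\]
for every real $k$ with $1\le k\le\log n$. The random graph DRSample of \cite{ABH17} has this property with probability $1-o(1)$.
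\end{theorem}

For $e=\Theta(n\log\log n/\log n)$ deletions, the best depth previously guaranteed in a graph of constant indegree was $n/(\log n)^{1+\log\log n}$ \cite{BC21}. Taking $k=\frac12\log\log n$ gives depth $\Omega(n/\sqrt{\log n})$. What matters is that the surviving path is now longer than the number of deleted vertices, since this is what the pebbling argument needs.

We prove a stronger statement, Theorem~\ref{thm:intervals}, which covers all indegrees and allows each deletion to remove an interval of $\Theta(n/e)$ consecutive vertices. For $k=\frac12\log\log n$ it gives the block depth-robustness of DRSample that was conjectured in \cite{BHK19}.

The second theorem determines the largest possible pebbling cost.

\begin{theorem}\label{thm:pebble}
For all large $N$ and all integers $\delta\ge2$, the maximum of $\cc(G)$ over $N$-vertex DAGs of indegree at most $\delta$ is
\[
\Theta\left(N^2\min\left\{1,\ \frac{\delta\log\log N}{\log N}\right\}\right),
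\]
where the implied constants are absolute.
\end{theorem}

So the generic attack of Alwen and Blocki \cite{AB16}, which supplies the upper bound, is optimal. Also, the least indegree that permits cost $\Omega(N^2)$ is $\Theta(\log N/\log\log N)$.

The third theorem concerns the deletion of a fixed fraction $\alpha$ of the edges. In this setting Valiant's lemma reduces depth $D$ to $O(D^{1-\alpha})$. The correct exponent is smaller.

\begin{theorem}\label{thm:exponent}
Let $0<\alpha<1/2$.
\begin{enumerate}
\item In every DAG of depth $D$, one can delete at most an $\alpha$ fraction of the edges and leave depth at most $D^{1-2\alpha+o(1)}$. The $o(1)$ term depends only on $D$.
\item For every $\eta>0$ there is a $\Delta$ such that, for all large $n$, some $n$-vertex DAG of indegree at most $\Delta$ has depth at least $n^{1-2\alpha-\eta}$ after every deletion of at most an $\alpha$ fraction of its edges. Neither $\Delta$ nor the graph depends on $\alpha$.
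\end{enumerate}
\end{theorem}

All our graphs are sampled at random, and we do not give an explicit construction. The constants have not been optimized, and they are too weak to give useful bounds at the sizes used in practice.

\subsection{Techniques}

The graph in Theorem~\ref{thm:robust} is easy to describe. It has vertices $1,\ldots,n$, and vertex $v$ gets two parents.
\begin{enumerate}
\item The first parent is $v-1$.
\item The second is a random $u<v$, chosen with probability proportional to $1/(v-u)$.
\end{enumerate}
Up to constant factors in the probabilities, this is DRSample. Our contribution is the analysis.

The earlier analysis cuts the path into blocks and contracts each block to a vertex. With blocks of length about $\log n$, the contracted graph has enough edges to expand at each of the $\log n$ distance scales, and the argument of Erd\H{o}s, Graham and Szemer\'edi \cite{EGS75} applies. But $n/\log n$ deletions then suffice to hit every block. To survive $k$ times as many deletions, the blocks must be $k$ times shorter. The contracted graph now has average degree about $1/k$ at each scale, so no single scale expands. We need an argument that adds up small contributions from all scales.

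We get one by studying labelings. If a graph has depth $D$, its vertices can be labeled with $D$ values so that the label increases along every edge. Call a pair $i<j$ a \emph{conflict} if the label of $i$ is at least the label of $j$, and give this pair weight $1/(j-i)$. We prove that every labeling of $m$ consecutive points with $D$ values has total conflict weight at least $\frac m2\ln(m/D)$. A labeling with few values is therefore very unlikely to increase along a fresh set of random edges.

This is where we use the idea of Saks and Seshadhri \cite{SS13}. Their streaming algorithm builds an increasing subsequence while forgetting most of its input. An index of age $s$ is remembered with probability about $\log n/s$, independently of the others. Their analysis discards the \emph{dangerous intervals}, in which the target subsequence is sparse. Outside these intervals, the algorithm is likely to remember some useful index.

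We drop the oversampling factor $\log n$ and ask the opposite question: how likely is a position to have forgotten \emph{every} index that conflicts with it? The probability is at least $\exp(-w)$, where $w$ is the conflict weight at that position. We couple the memories of different positions so that the positions where this happens form an increasing subsequence. There are at most $D$ such positions, and the inequality follows. Dangerous intervals then extend it to labelings from which half of the points have been deleted.

One difficulty remains. The labeling depends on the graph, and there are too many labelings for a union bound. However, the depth of a vertex is witnessed by a single incoming edge. We split the random edges entering each block into two bundles and guess which bundle holds the witness. This costs one bit per block. The guessed bundles determine the labeling, and the other bundles are still fresh.

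\subsection{Previous work}

Erd\H{o}s, Graham and Szemer\'edi \cite{EGS75} constructed $(\Omega(n),\Omega(n))$-depth-robust graphs of logarithmic indegree. Alwen, Blocki and Pietrzak \cite{ABP17} turned these into $(\Omega(n/\log n),\Omega(n))$-depth-robust graphs of indegree $2$. They also proved that an $(e,d)$-depth-robust graph has pebbling cost at least $ed$. By Valiant's lemma, this product is always $O(n^2/\log n)$ for constant indegree. Alwen, Blocki and Harsha \cite{ABH17} obtained the same parameters with DRSample, and Blocki, Cinkoske, Lee and Son \cite{BCLS22} obtained them explicitly.

At the other end of the range, Schnitger \cite{Sch83} constructed $(\Omega(n),n^{1-\varepsilon})$-depth-robust graphs of constant indegree for each fixed $\varepsilon>0$. Cs\'oka and Grabowski \cite{CG20} gave another random construction that withstands linearly many deletions. Their analysis applies entropy to depth labelings, and it is the closest to ours in spirit.

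For intermediate $k$, the closest result is that of Blocki and Cinkoske \cite{BC21} quoted above. It comes from a reduction of vertex robustness to edge robustness. Blocki et al.\ \cite{BHK19} proved that, under their conjecture, DRSample with a bit-reversal layer on top has cost $\Omega(n^2\log\log n/\log n)$. Our deduction of Theorem~\ref{thm:pebble} follows their two-layer design, with a simpler top layer that works for every indegree. It also uses the averaging argument of \cite{ABP17}. The contraction of blocks is taken from \cite{ABP17,ABH17}.

Abboud, Bringmann, Dell and Nederlof \cite{ABDN18} asked for an improvement on Valiant's bound $D^{1-\alpha}$, even if only paths that start at sources of the original graph are counted. Part 1 of Theorem~\ref{thm:exponent} gives one. Part 2 does not address their restricted variant.

Several other ingredients have earlier sources. Saks and Seshadhri credit memories that thin out with age to Gopalan et al.\ \cite{GJKK07}, and a covering argument like the one for dangerous intervals already appears in \cite{EGS75}. Our coupling of the memories is the ancestor relation of a random search tree \cite{SA96}. The reason it yields an increasing subsequence is the common-ancestor argument from the sortedness tester of Erg\"un et al.\ \cite{EKK00}. The guessing of witnesses is a sample compression argument in the sense of Littlestone and Warmuth \cite{LW86}.

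\section{Labelings and harmonic graphs}

This section fixes notation and states the technical result from which Theorem~\ref{thm:robust} and the lower bound of Theorem~\ref{thm:pebble} follow.

\subsection{Labelings and their conflicts}

We write $[m]=\{1,\ldots,m\}$, and an \emph{interval} is a set of consecutive integers. Let $W$ be a finite set of integers. A \emph{labeling} of $W$ is a function $h:W\to\mathbb Z$.
\begin{itemize}
\item Two points $i<j$ of $W$ \emph{conflict} with each other if $h(i)\ge h(j)$.
\item The \emph{conflict weight} at $p\in W$ is $w_h(p)=\sum_j 1/|j-p|$, summed over the points $j$ that conflict with $p$.
\item The \emph{total conflict weight} is $V(h)=\frac12\sum_{p\in W}w_h(p)$. It is the sum of $1/(j-i)$ over all conflicting pairs $i<j$.
\item $\LIS(h)$ is the largest size of a subset of $W$ on which $h$ is strictly increasing. If $h$ takes values in $[D]$, then $\LIS(h)\le D$.
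\item The \emph{depth labeling} of a DAG assigns to each vertex $v$ the largest number of vertices on a path ending at $v$. It increases strictly along every edge.
\end{itemize}

\subsection{Harmonic graphs and the main result}

Fix a constant $\kappa\in(0,1]$, and put $C=2800/\kappa$.

\begin{definition}\label{def:harmonic}
Let $\Delta\ge1$ be an integer. A \emph{$\Delta$-harmonic graph} is a random DAG on $[n]$ of the following form. It contains the path $1\to2\to\cdots\to n$. In addition, each vertex $v\ge3$ makes $\Delta$ \emph{draws}. A draw of $v$ lands on a vertex $u<v$ and adds the edge $u\to v$. All draws are independent, and each draw of $v$ satisfies
\begin{equation}\label{eq:harmonic}
\Pr[\text{the draw lands on }u]\ \ge\ \frac{\kappa}{(v-u)\log n}\qquad\text{for }1\le u\le v-2.
\end{equation}
\end{definition}

The indegree is at most $\Delta+1$. Probabilities proportional to $1/(v-u)$ satisfy (\ref{eq:harmonic}) with $\kappa=1/2$. DRSample chooses one of $O(\log v)$ dyadic ranges uniformly, and then chooses the distance $v-u\ge2$ uniformly from that range. The range containing a distance $r$ has $O(r)$ elements, so DRSample is $1$-harmonic for an absolute constant $\kappa$.

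For a positive integer $a$, let $m=\lfloor n/(5a)\rfloor$. The \emph{$a$-blocks} are the intervals
\[
B_j=\{5a(j-1)+1,\ldots,5aj\},\qquad j\in[m].
\]
If $n\ge100$ and $a\le\sqrt n$, then $m\ge n/(10a)\ge\sqrt n/10$.

\begin{theorem}\label{thm:main}
Let $n\ge100$ and let $G$ be a $\Delta$-harmonic graph on $[n]$. With probability at least $1-\sqrt n\exp(-\sqrt n/10)$, the following holds for every integer $1\le a\le\sqrt n$. The union of any collection of at least half of the $a$-blocks induces a subgraph of $G$ of depth at least
\[
\frac1{40}\,n^{1-C/(a\Delta)}.
\]
\end{theorem}

\section{The analysis}

We first bound the conflict weight for labelings of an interval, and then for labelings with holes. The random graph enters only in Section~\ref{sec:proofmain}.

\subsection{Forgetting the conflicts}

\begin{lemma}\label{lem:forget}
Every labeling $h$ of $[m]$ satisfies
\[
\LIS(h)\ \ge\ \sum_{p=1}^m\exp(-w_h(p)).
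\]
\end{lemma}

\begin{proof}
Choose independent uniform \emph{priorities} $x_1,\ldots,x_m\in[0,1]$. They are distinct with probability $1$. For $j\ne p$, say that $p$ \emph{remembers} $j$ if $x_j$ is the largest priority in the interval with endpoints $j$ and $p$, both included. Call $p$ \emph{clean} if it remembers no point that conflicts with it.

The labeling is strictly increasing on the clean points. To see this, let $p<q$ be clean, and let $z$ have the largest priority in $[p,q]$. If $z\in\{p,q\}$, then one of $p,q$ remembers the other, so $h(p)<h(q)$. Otherwise both remember $z$, so $h(p)<h(z)<h(q)$. Taking expectations gives
\begin{equation}\label{eq:clean}
\LIS(h)\ \ge\ \sum_{p=1}^m\Pr[p\text{ is clean}].
\end{equation}

Now fix $p$ and read the priorities in the order $x_p,x_{p-1},\ldots,x_1$. The rank of the $s$th term among the first $s$ terms is uniform on $[s]$. These ranks are independent, because sequences of such ranks correspond bijectively to orderings of the terms. Hence $p$ remembers each $j<p$ with probability $1/(p-j+1)$, and these events are independent. Let $E^-$ be the event that $p$ remembers no conflicting point on its left. With $j$ ranging over the points to the left of $p$ that conflict with $p$,
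\[
\Pr[E^-]=\prod_j\Bigl(1-\frac1{p-j+1}\Bigr)=\prod_j\Bigl(1+\frac1{p-j}\Bigr)^{-1}\ge\exp\Bigl(-\sum_j\frac1{p-j}\Bigr).
\]
The symmetric bound holds for the corresponding event $E^+$ on the right. Therefore $\Pr[E^-]\Pr[E^+]\ge\exp(-w_h(p))$.

Conditioned on $x_p=y$, the events $E^-$ and $E^+$ are independent. Let $f(y)$ and $g(y)$ be their conditional probabilities. Raising $x_p$ can only shrink the set that $p$ remembers, so $f$ and $g$ are nondecreasing. Integrating the inequality $(f(y)-f(y'))(g(y)-g(y'))\ge0$ over $[0,1]^2$ gives $\int fg\ge\int f\int g$. Thus
\[
\Pr[p\text{ is clean}]=\int_0^1f(y)g(y)\,dy\ \ge\ \Pr[E^-]\Pr[E^+]\ \ge\ \exp(-w_h(p)).
\]
Substituting into (\ref{eq:clean}) proves the lemma.
\end{proof}

\begin{corollary}\label{cor:weight}
Every labeling $h:[m]\to[D]$ satisfies $V(h)\ge\frac m2\ln(m/D)$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:forget} and convexity give $D\ge\LIS(h)\ge m\exp(-2V(h)/m)$.
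\end{proof}

\subsection{Labelings with holes}

Deleting points can make conflicts cheap, because two surviving neighbors may be far apart. The next lemma shows that for many surviving points this costs only a constant factor. Its proof uses the dangerous intervals of \cite{SS13}.

\begin{lemma}\label{lem:holes}
Let $W\subseteq[m]$ with $|W|\ge m/2$. Every labeling $h:W\to[D]$ satisfies
\[
D\ \ge\ \frac m4\exp\bigl(-128\,V(h)/m\bigr).
\]
\end{lemma}

\begin{proof}
Call an interval $I\subseteq[m]$ \emph{dangerous} if $|W\cap I|<|I|/8$. Let $Z$ be the set of points of $W$ that are not an endpoint of any dangerous interval.

We cover the left endpoints of dangerous intervals greedily. At each step, take the smallest left endpoint not yet covered, and choose a dangerous interval that starts there. The chosen intervals are disjoint, so together they contain at most $m/8$ points of $W$. Hence at most $m/8$ points of $W$ are left endpoints of dangerous intervals. The same bound holds for right endpoints, and so $|Z|\ge m/4$.

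Next we close up the holes. Let $\rho:W\to[\,|W|\,]$ be the increasing bijection, and let $h'=h\circ\rho^{-1}$. Two points conflict under $h$ exactly when their images conflict under $h'$. Take $p\in Z$ and $j\in W\setminus\{p\}$, and put $s=|\rho(j)-\rho(p)|$. The interval with endpoints $p$ and $j$ contains $s+1$ points of $W$ and is not dangerous. So $|j-p|\le8(s+1)\le16s$. It follows that $w_{h'}(\rho(p))\le16\,w_h(p)$ for all $p\in Z$.

Apply Lemma~\ref{lem:forget} to $h'$, keep only the terms that come from $Z$, and use convexity:
\[
D\ \ge\ \sum_{p\in Z}\exp(-16\,w_h(p))\ \ge\ |Z|\exp\Bigl(-\frac{32\,V(h)}{|Z|}\Bigr)\ \ge\ \frac m4\exp\Bigl(-\frac{128\,V(h)}m\Bigr).\qedhere
\]
\end{proof}

\subsection{The depth bound of Theorem~\ref{thm:main}}\label{sec:proofmain}

Fix $a$, and let $B_1,\ldots,B_m$ be the $a$-blocks. We use the following objects.
\begin{itemize}
\item Each block $B_j$ is cut into five intervals $B_j^1,\ldots,B_j^5$ of length $a$, listed from left to right.
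\item For $s\in\{1,2\}$, the \emph{bundle} $(j,s)$ consists of the draws made by the vertices of $B_j^s$. For $j\ge2$ it has $a\Delta$ draws. Different bundles are independent.
\item For $i<j$, the bundle $(j,s)$ \emph{creates the link} $i\to j$ if one of its draws lands in $B_i^4$.
\item For $W\subseteq[m]$, let $M_W$ be the DAG on $W$ whose edges are all the links between points of $W$. Let $h_W$ be its depth labeling.
\item A \emph{selector} for $W$ is a function $\sigma:W\to\{1,2\}$. For $j\in W$, the bundle $(j,\sigma(j))$ is \emph{selected}, and the other bundle of $j$ is \emph{unselected}. Let $h_{W,\sigma}$ be the depth labeling of the DAG on $W$ that has only the links created by selected bundles.
\end{itemize}
Set
\[
V_0=\frac{15\,m\log n}{\kappa a\Delta}.
\]
Call a pair $(W,\sigma)$ \emph{bad} if $V(h_{W,\sigma})\ge V_0$ and $h_{W,\sigma}$ increases strictly along every edge of $M_W$. The theorem follows from three claims.

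\begin{claim}\label{clm:lift}
If $M_W$ has depth $D$, then $\bigcup_{j\in W}B_j$ induces a subgraph of $G$ of depth at least $aD$.
\end{claim}

\begin{claim}\label{clm:select}
For every outcome of the draws and every $W$, some selector $\sigma$ has $h_{W,\sigma}=h_W$.
\end{claim}

\begin{claim}\label{clm:bad}
Each fixed pair $(W,\sigma)$ is bad with probability at most $\exp(-3m)$.
\end{claim}

There are $3^m$ pairs $(W,\sigma)$. By Claim~\ref{clm:bad}, the probability that some pair is bad is at most $3^m\exp(-3m)\le\exp(-m)\le\exp(-\sqrt n/10)$.

Suppose that no pair is bad, and let $|W|\ge m/2$. Take $\sigma$ from Claim~\ref{clm:select}. The labeling $h_{W,\sigma}=h_W$ increases along every edge of $M_W$, so $V(h_W)<V_0$. By Lemma~\ref{lem:holes} and Claim~\ref{clm:lift}, the blocks indexed by $W$ induce a subgraph of depth at least
\[
\frac{am}4\exp\Bigl(-\frac{128\,V_0}m\Bigr)\ \ge\ \frac n{40}\exp\Bigl(-\frac{1920\log n}{\kappa a\Delta}\Bigr)\ \ge\ \frac1{40}\,n^{1-C/(a\Delta)}.
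\]
The last step uses $1920/\ln2<2800$. A union bound over the at most $\sqrt n$ values of $a$ gives Theorem~\ref{thm:main}. We turn to the claims.

\begin{proof}[Proof of Claim~\ref{clm:lift}]
Take a path with $D$ vertices in $M_W$. Each link $i\to j$ on it comes from an edge of $G$ that goes from $B_i^4$ to $B_j^1\cup B_j^2$. Join these edges by walking forward inside the blocks. Start at the first vertex of the first block, and stop at the last vertex of the last block. The resulting path contains all of $B_j^3$ for each of the $D$ blocks that it visits.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:select}]
If $h_W(j)>1$, then $M_W$ has a link $i\to j$ with $h_W(i)=h_W(j)-1$. Let $\sigma(j)$ select a bundle that creates this link. If $h_W(j)=1$, choose $\sigma(j)$ arbitrarily. Induction on $j$ gives $h_{W,\sigma}(j)\ge h_W(j)$. The reverse inequality holds because the selected links form a subgraph of $M_W$.
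\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:bad}]
Condition on the selected bundles. This fixes $h=h_{W,\sigma}$, and we may assume that $V(h)\ge V_0$. For $j\in W$, put
\[
A_j=\{i\in W: i<j,\ h(i)\ge h(j)\},\qquad \ell_j=\sum_{i\in A_j}\frac1{j-i}.
\]
Then $\sum_{j\in W}\ell_j=V(h)$.

Let $i<j$, $u\in B_i^4$ and $v\in B_j^1\cup B_j^2$. We have $v-u\le5a(j-i)$. We also have $v-u\ge2$, since $B_i^5$ lies between $u$ and $v$. By (\ref{eq:harmonic}), a draw of $v$ lands in $B_i^4$ with probability at least $\kappa/(5(j-i)\log n)$. So each draw in the unselected bundle of $j$ lands in $\bigcup_{i\in A_j}B_i^4$ with probability at least $\kappa\ell_j/(5\log n)$.

If any such draw does so, then $M_W$ has an edge along which $h$ fails to increase, and the pair is not bad. These draws are independent of each other and of the conditioning. Hence the conditional probability that the pair is bad is at most
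\[
\prod_{j\in W}\exp\Bigl(-a\Delta\cdot\frac{\kappa\ell_j}{5\log n}\Bigr)=\exp\Bigl(-\frac{\kappa a\Delta\,V(h)}{5\log n}\Bigr)\le\exp(-3m).\qedhere
\]
\end{proof}

\section{Applying Theorem~\ref{thm:main} to depth-robustness and pebbling}

For depth-robustness we only have to choose the block length. Theorem~\ref{thm:robust} is the case $\Delta=1$ of the next statement, with intervals that consist of one vertex.

\begin{theorem}\label{thm:intervals}
Let $c=1/(40C)$ and let $G$ be a $\Delta$-harmonic graph on $[n]$. With probability $1-o(1)$, the following holds for all real $1\le k\le\log n$. Put
\[
e=\Bigl\lfloor cn\min\Bigl\{1,\frac{\Delta k}{\log n}\Bigr\}\Bigr\rfloor.
\]
After the deletion of at most $e$ intervals, each with at most $n/(8e)$ vertices, the depth of $G$ is at least $n/(40\cdot2^k)$.
\end{theorem}

\begin{proof}
Assume the conclusion of Theorem~\ref{thm:main}. For large $n$ we have $\sqrt n\le e\le n/20$. Let $a=\lfloor n/(20e)\rfloor$. Then $1\le a\le\sqrt n$ and $a\ge n/(40e)$, and the number of $a$-blocks is $m\ge4e$.

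A deleted interval has at most $n/(8e)\le5a$ vertices, so it meets at most two blocks. At least $m-2e\ge m/2$ blocks are therefore untouched. Since
\[
\frac C{a\Delta}\le\frac{40Ce}{\Delta n}\le\frac k{\log n},
\]
they induce a subgraph of depth at least $\frac1{40}n^{1-k/\log n}=n/(40\cdot2^k)$.
\end{proof}

For pebbling we add a second path that repeatedly asks for the last vertex of every block. To advance along this path, a pebbling must either keep many pebbles or keep recomputing most of the blocks. We show that both options are expensive. The upper bound of Theorem~\ref{thm:pebble} is due to \cite{AB16}, and Appendix~\ref{app:upper} contains a proof.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:pebble}]
Let $n=\lfloor N/2\rfloor$, $\Delta=\delta-1$ and $\kappa=1/2$. Fix an outcome $G$ of a $\Delta$-harmonic graph on $[n]$ that satisfies the conclusion of Theorem~\ref{thm:main}. Put
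\[
a=\Bigl\lceil\frac{2C\log n}{\Delta\log\log n}\Bigr\rceil,\qquad m=\Bigl\lfloor\frac n{5a}\Bigr\rfloor,\qquad g=\Bigl\lceil\frac m\Delta\Bigr\rceil.
\]
Once $n$ exceeds an absolute constant, we have $a\le\sqrt n$ and
\[
g\ \le\ \frac{n\log\log n}{10C\log n}+1\ \le\ \frac n{40\sqrt{\log n}}\ \le\ \frac1{40}\,n^{1-C/(a\Delta)}.
\]
So the union of any $m/2$ or more $a$-blocks contains a path with $g$ vertices.

Extend $G$ to a graph $G^+$ on $[2n]$. For $t\in[n]$, the parents of $n+t$ are $n+t-1$ and the last vertices of the blocks whose indices are congruent to $(t-1)\Delta+1,\ldots,t\Delta$ modulo $m$. The indegree is at most $\delta$. Since $g\Delta\ge m$, the last vertex of each block has a child among any $g$ consecutive new vertices. If $N$ is odd, add an isolated vertex.

Fix a pebbling of $G^+$. The rules of the game imply the following.
\begin{quote}
$(*)$ Suppose that a path with $\ell$ vertices carries no pebble at time $u_0$, and that its last vertex carries a pebble at time $u>u_0$. Then every vertex of the path receives a pebble during $(u_0,u]$. The first times at which this happens increase strictly along the path, so $u-u_0\ge\ell$.
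\end{quote}
Let $\tau_t$ be the first time at which $n+t$ carries a pebble. The vertex $2n$ is a sink, so these times exist, and $\tau_0<\tau_1<\cdots<\tau_n$. For each $t=0,2g,4g,\ldots$ with $t+2g\le n$, call the time interval $[\tau_t,\tau_{t+2g})$ a \emph{phase}. The phases are disjoint. We show that the sum of $|P_u|$ over the times $u$ of any phase is at least $gm/4$.

Suppose that some phase $[\tau_t,T)$, where $T=\tau_{t+2g}$, has a smaller sum. The interval $[\tau_t,\tau_{t+g})$ contains at least $g$ times, so one of them, say $s$, has $|P_s|<m/4$. By averaging, there is also a residue class modulo $g$ such that the sum of $|P_u|$ over the times $u\in(s,T)$ in this class is less than $m/4$. Let $Q$ consist of these times together with $s$, and let $S=\bigcup_{u\in Q}P_u$. Then $|S|<m/2$. So at least $m/2$ blocks are disjoint from $S$, and their union contains a path $v_1\to\cdots\to v_g$.

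Let $z$ be the last vertex of the block that contains $v_g$. It is a parent of one of $n+t+g+1,\ldots,n+t+2g$. That child is first pebbled at a time in $(\tau_{t+g},T]$, so $z$ carries a pebble at some time in $(s,T)$. The block contains a path from $v_g$ to $z$, and it has no pebble at time $s$. By $(*)$, the vertex $v_g$ carries a pebble at some time $u\in(s,T)$.

Since $v_g\notin S$, we have $u\notin Q$. Let $u_0$ be the largest element of $Q$ below $u$. The interval $(u_0,u]$ lies in $(s,T)$ and misses the chosen residue class, so $u-u_0<g$. On the other hand, the path $v_1\to\cdots\to v_g$ carries no pebble at time $u_0$, so $(*)$ gives $u-u_0\ge g$. This is a contradiction.

There are $\lfloor n/(2g)\rfloor\ge n/(4g)$ phases. Hence
\[
\cc(G^+)\ \ge\ \frac{nm}{16}\ \ge\ \frac{n^2}{160\,a}\ =\ \Omega\Bigl(N^2\min\Bigl\{1,\frac{\delta\log\log N}{\log N}\Bigr\}\Bigr).\qedhere
\]
\end{proof}

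\section{The exact exponent for edge deletion}

Valiant's argument divides the edges into classes and deletes the smallest classes entirely. We observe that it is almost as effective to delete about half of each of these classes. Corollary~\ref{cor:weight} will then show that nothing more can be saved. Valiant's lemma is the case $b=2$, $K=1$ of the next statement.

\begin{lemma}\label{lem:reduce}
Let $b,K,L\ge1$ and $0\le k\le L$ be integers. A DAG with $M$ edges and depth at most $b^L$ has a set of at most
\[
\frac{1+1/K}{2}\cdot\frac{kM}L
\]
edges whose deletion leaves depth at most $b^{L-k}K^k$.
\end{lemma}

\begin{proof}
Let $h$ be the depth labeling. Give each vertex $v$ the string of $L$ digits that represents $h(v)-1$ in base $b$. The \emph{class} of an edge is the most significant position at which the strings of its endpoints differ. At that position the tail has the smaller digit. Let $J$ be a set of $k$ classes that together contain at most $kM/L$ edges.

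Choose a uniformly random function $\phi:\{0,\ldots,b-1\}\to[K]$. Consider an edge whose class is in $J$, and let $x<y$ be the digits of its tail and head at that position. Delete the edge if $\phi(x)\ge\phi(y)$. This has probability $(1+1/K)/2$, so some $\phi$ deletes no more than the stated number of edges.

Now apply this $\phi$ to the digits in the positions of $J$, in every string. The new strings increase lexicographically along each remaining edge. Indeed, the digits before the class of the edge are still equal, and the digit at its class still increases. There are at most $b^{L-k}K^k$ new strings, and this bounds the depth.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm:exponent}]
We may assume that $D\ge2$. Apply Lemma~\ref{lem:reduce} with
\[
L=K=\bigl\lceil\sqrt{\log D}\,\bigr\rceil,\qquad b=\bigl\lceil D^{1/L}\bigr\rceil,\qquad k=\Bigl\lfloor\frac{2\alpha L^2}{L+1}\Bigr\rfloor.
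\]
The deleted fraction is at most $(L+1)k/(2L^2)\le\alpha$. Since $k\ge2\alpha L-2$ and $b\le2D^{1/L}$, the remaining depth is at most $(2L)^LD^{1-2\alpha+2/L}=D^{1-2\alpha+o(1)}$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm:exponent}]
Choose $\Delta\ge2$ so large that, for all $\alpha\in[0,1/2]$,
\begin{equation}\label{eq:Delta}
\frac{2\bigl(\alpha\Delta+1+\sqrt{\Delta\ln(\Delta+1)}\bigr)}{\Delta-1}\ \le\ 2\alpha+\frac\eta2.
\end{equation}
Let $H=\sum_{r=1}^n1/r$. Each vertex $v\in[n]$ makes $\Delta$ draws, and all draws are independent. For each $u<v$, a draw of $v$ produces the edge $u\to v$ with probability $1/((v-u)H)$. With the remaining probability it produces nothing. Let $G$ be the graph of the produced edges, with repeated edges merged.

Let $X$ count the pairs of draws that produce the same edge. Then
\[
\mathbb E[X]\le n\binom\Delta2\sum_{r\ge1}\frac1{r^2H^2}\le\frac{n\Delta^2}{H^2}.
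\]
By Markov's inequality, $X\le n$ with probability $1-o(1)$.

In this proof a \emph{selector} $\sigma$ chooses at most one draw of each vertex, so there are $(\Delta+1)^n$ selectors. Let $h_\sigma$ be the depth labeling of the graph on $[n]$ produced by the selected draws. Let $Y_\sigma$ count the unselected draws that produce an edge whose endpoints conflict under $h_\sigma$.

Fix $\sigma$ and condition on the selected draws. Then $Y_\sigma$ is a sum of at most $\Delta n$ independent $0/1$ variables, and its mean is at least $(\Delta-1)V(h_\sigma)/H$. By Hoeffding's inequality \cite{Hoe63}, such a sum falls at least $\lambda$ below its mean with probability at most $\exp(-2\lambda^2/(\Delta n))$. For $\lambda=n\sqrt{\Delta\ln(\Delta+1)}$ this bound equals $(\Delta+1)^{-2n}$. By a union bound, for large $n$ we can fix an outcome in which $X\le n$ and
\begin{equation}\label{eq:Y}
Y_\sigma\ \ge\ \frac{(\Delta-1)V(h_\sigma)}H-\lambda\qquad\text{for every selector }\sigma.
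\end{equation}

Let $F$ contain at most an $\alpha$ fraction of the edges of $G$, so that $|F|\le\alpha\Delta n$. Let $h$ be the depth labeling of $G-F$, and let $D$ be its largest value. For each $v$ with $h(v)>1$, select a draw that produces an edge $u\to v$ of $G-F$ with $h(u)=h(v)-1$. Select nothing at the other vertices. By induction on $v$, this selector $\sigma$ has $h_\sigma=h$.

Every edge of $G$ whose endpoints conflict under $h$ lies in $F$. An edge produced by $\mu$ draws contributes $\binom\mu2\ge\mu-1$ to $X$. Hence $Y_\sigma\le|F|+X\le\alpha\Delta n+n$. Combining this with Corollary~\ref{cor:weight}, (\ref{eq:Y}) and (\ref{eq:Delta}) gives
\[
\ln\frac nD\ \le\ \frac{2V(h)}n\ \le\ \frac{2H(\alpha\Delta n+n+\lambda)}{(\Delta-1)n}\ \le\ \Bigl(2\alpha+\frac\eta2\Bigr)H.
\]
Since $H\le1+\ln n$, the right side is at most $(2\alpha+\eta)\ln n$ for large $n$. Thus $D\ge n^{1-2\alpha-\eta}$.
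\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDN18} A.~Abboud, K.~Bringmann, H.~Dell and J.~Nederlof. More consequences of falsifying SETH and the orthogonal vectors conjecture. In \emph{STOC}, 2018. arXiv:1805.08554.

\bibitem{AB16} J.~Alwen and J.~Blocki. Efficiently computing data-independent memory-hard functions. In \emph{CRYPTO}, 2016. IACR ePrint 2016/115.

\bibitem{ABH17} J.~Alwen, J.~Blocki and B.~Harsha. Practical graphs for optimal side-channel resistant memory-hard functions. In \emph{ACM CCS}, 2017.

\bibitem{ABP17} J.~Alwen, J.~Blocki and K.~Pietrzak. Depth-robust graphs and their cumulative memory complexity. In \emph{EUROCRYPT}, 2017.

\bibitem{AS15} J.~Alwen and V.~Serbinenko. High parallel complexity graphs and memory-hard functions. In \emph{STOC}, 2015.

\bibitem{BC21} J.~Blocki and M.~Cinkoske. A new connection between node and edge depth robust graphs. In \emph{ITCS}, 2021. arXiv:1910.08920.

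\bibitem{BCLS22} J.~Blocki, M.~Cinkoske, S.~Lee and J.~Y.~Son. On explicit constructions of extremely depth robust graphs. In \emph{STACS}, 2022. arXiv:2110.04190.

\bibitem{BHK19} J.~Blocki, B.~Harsha, S.~Kang, S.~Lee, L.~Xing and S.~Zhou. Data-independent memory hard functions: new attacks and stronger constructions. In \emph{CRYPTO}, 2019. IACR ePrint 2018/944.

\bibitem{CG20} E.~Cs\'oka and {\L}.~Grabowski. On directed analogues of expander and hyperfinite graph sequences. arXiv:2008.08680, 2020.

\bibitem{EGS75} P.~Erd\H{o}s, R.~L.~Graham and E.~Szemer\'edi. On sparse graphs with dense long paths. \emph{Computers and Mathematics with Applications}, 1:365--369, 1975.

\bibitem{EKK00} F.~Erg\"un, S.~Kannan, R.~Kumar, R.~Rubinfeld and M.~Viswanathan. Spot-checkers. \emph{Journal of Computer and System Sciences}, 60:717--751, 2000.

\bibitem{GJKK07} P.~Gopalan, T.~S.~Jayram, R.~Krauthgamer and R.~Kumar. Estimating the sortedness of a data stream. In \emph{SODA}, 2007.

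\bibitem{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 58:13--30, 1963.

\bibitem{LW86} N.~Littlestone and M.~Warmuth. Relating data compression and learnability. Manuscript, 1986.

\bibitem{SS13} M.~Saks and C.~Seshadhri. Space efficient streaming algorithms for the distance to monotonicity and asymmetric edit distance. In \emph{SODA}, 2013. First version on arXiv, April 2012.

\bibitem{Sch83} G.~Schnitger. On depth-reduction and grates. In \emph{FOCS}, 1983.

\bibitem{SA96} R.~Seidel and C.~R.~Aragon. Randomized search trees. \emph{Algorithmica}, 16:464--497, 1996.

\bibitem{Val77} L.~G.~Valiant. Graph-theoretic arguments in low-level complexity. In \emph{MFCS}, 1977.

\end{thebibliography}

\appendix

\section{The upper bound of Theorem~\ref{thm:pebble}}\label{app:upper}

We give the strategy of Alwen and Blocki \cite{AB16} in a form that shows the dependence on $\delta$. Let $G$ have $N$ vertices and indegree at most $\delta$. Pebbling the vertices in topological order, with no removals, costs at most $N^2$. It remains to prove the bound $O(\delta N^2\log\log N/\log N)$.

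Apply Lemma~\ref{lem:reduce} with $b=2$, $K=1$, $L=\lceil\log N\rceil$ and $k=\lceil2\log\log N\rceil$. Let $S$ be the set of heads of the deleted edges. Then $|S|=O(\delta N\log\log N/\log N)$, and $G-S$ has depth $d\le2N/\log^2N$.

Cut a topological order into at most $\lceil\log N\rceil$ consecutive groups, each with at most $g=\lceil N/\log N\rceil$ vertices. We process the groups in order, and we never remove a pebble from $S$. Each group takes two stages.
\begin{enumerate}
\item For $d$ steps, remove nothing, and pebble every vertex of the earlier groups whose parents all carry pebbles. The vertices of $S$ in those groups are pebbled from the start. After $i$ steps, so is every vertex of those groups whose depth label in $G-S$ is at most $i$. At the end of the stage, all vertices of the earlier groups carry pebbles. The cost is at most $dN$.
\item Keep only the pebbles on $S$ and on the parents of vertices of the current group. Then pebble the vertices of the group in order, one per step. The cost is at most $g(|S|+(\delta+1)g)$.
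\end{enumerate}
Every vertex is pebbled at some time. The total cost is
\[
O\Bigl(\frac{N^2}{\log N}+N|S|+\frac{\delta N^2}{\log N}\Bigr)=O\Bigl(\frac{\delta N^2\log\log N}{\log N}\Bigr).
\]
This completes the proof of Theorem~\ref{thm:pebble}. \qed

\end{document}
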